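# Weakly interpolating sequences in plane domains and in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carleson proved that a sequence in the unit disc is interpolating for $H^\infty$ as soon as the data that are one at a single point and zero at the others can be interpolated with a uniform bound. P. W. Jones asked whether this is true in every plane domain. We show that it is not. For an $n$-connected domain, we use the Ahlfors map to prove Carleson's theorem with a bound that depends on $n$ but not on the shape of the domain, and we show that the dependence on $n$ cannot be removed. We also show that the theorem fails in the polydisc, in the ball, and in every bounded domain with $C^2$ boundary in $\mathbb C^d$, $d\ge2$. In all these examples, the norms of the functions that interpolate the special data tend to one.

## 1. Introduction

One of the remarkable facts about bounded holomorphic functions on the unit disc is that an arbitrary interpolation problem is no harder than the simplest ones. This fact can be stated without mentioning the geometry of the disc, and so it is natural to expect it to hold in other domains. We shall see that it does not.

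Suppose that $D$ is a domain in $\mathbb C^d$. A sequence $\{p_j\}$ in $D$ is *interpolating* if every bounded sequence of numbers is the sequence of values $\{F(p_j)\}$ of some $F\in H^\infty(D)$. It is *weakly interpolating* if there are functions $F_j\in H^\infty(D)$ with
$$F_j(p_k)=\delta_{jk}\qquad\text{and}\qquad\sup_j\|F_j\|_\infty<\infty .$$
(The terms "dual bounded" and "strongly separated" are also used.) Interpolating sequences are weakly interpolating. Carleson [7] proved the converse in the disc, and it also holds in finitely connected domains (see Stout [13]). Jones asked whether it holds in every plane domain; this is Problem 9.11 in Hayman and Lingham [10].

The same question arises in several variables. Berndtsson [5] gave a sufficient condition for interpolation in the ball. Berndtsson, Chang, and Lin [6] showed that the natural analogues of Carleson's conditions are not equivalent in the polydisc, and Agler and McCarthy [1] characterized the interpolating sequences of the bidisc by means of Gram matrices. Amar [2] proved that a weakly interpolating sequence in the ball is interpolating for $H^p$ for all $p<\infty$. To our knowledge, it has not been decided in the ball or the bidisc whether such a sequence is interpolating for $H^\infty$.

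In §3, we prove that if the functions $F_j$ are bounded by $W$ on an $n$-connected domain, then all data of modulus at most one can be interpolated with norm at most $700\,n^2W^5$. In §5, we prove that no bound independent of $n$ exists, and we answer Jones's question in the negative. In §6 and §7, we give counterexamples in the ball, the polydisc, and all bounded domains with $C^2$ boundary in dimension $d\ge2$. In each counterexample $\|F_j\|_\infty\to1$, and yet the sequence is not even a finite union of interpolating sequences.

Theorem 3.1 rests on Bell's observation [4] that the powers of an Ahlfors map split the Hardy space of an $n$-connected domain into mutually orthogonal layers of dimension $n$. This is what allows us to carry the problem to the disc in §3. The counterexamples need only the orthogonality of the powers of a coordinate on a circle, but they use it on infinitely many circles. We place the points so that a function taking the values $\pm1$ on them must have a definite amount of energy in infinitely many orthogonal layers, which a bounded function cannot have. The points are so far apart that they are *almost* weakly interpolating, and an elementary argument in §4 removes the word "almost".

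It is helpful to recall why nothing of the kind can happen in the disc. Let $\rho(z,w)=|z-w|/|1-\bar wz|$. If $F_j$ vanishes at the points $p_k$, $k\ne j$, then it is divisible by the corresponding Blaschke product. Hence $\prod_{k\ne j}\rho(p_j,p_k)\ge1/W$, and
$$\sum_k\bigl(1-\rho(p_j,p_k)^2\bigr)\le 1+2\log W .$$
Thus a single function $F_j$ controls a *sum* over all the points, and such sums are what one needs in order to interpolate. In an $n$-connected domain, we shall replace the Blaschke product by a matrix with $n$ rows, and the bound for the sum will grow with $n$.

## 2. The Ahlfors map and the interpolation constants

We collect here the known facts that we shall need. The unit disc is written $\mathbb D$.

Let $S$ be a countable subset of a domain $D$. We let $M_D(S)\in[0,\infty]$ denote the least number $M$ such that every function on $S$ bounded by one is the restriction of some $F\in H^\infty(D)$ with $\|F\|_\infty\le M$. We let $W_D(S)$ denote the least number that serves this purpose for the functions that are one at one point of $S$ and zero at the rest. The subscript is dropped when the domain is clear. By the open mapping theorem, $S$ is interpolating exactly when $M(S)<\infty$. Both constants increase with $S$ and with $D$. Montel's theorem shows that the least bounds are attained, and it also yields
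$$M(S)=\sup\{M(T):T\subset S\text{ finite}\},\tag{2.1}$$
$$M_{D_j}(T)\to M_D(T)\quad\text{if $T$ is finite and the domains $D_j$ increase to $D$.}\tag{2.2}$$

Now suppose that $\Omega$ is a bounded $n$-connected plane domain with $C^\infty$ boundary. An Ahlfors map $f$ of $\Omega$ is an $n$-to-one proper holomorphic map onto $\mathbb D$. Bell proved in [4, §3] that, for a suitable Ahlfors map, there are $n$ functions $E_1,\dots,E_n$ such that the products $E_if^k$, $1\le i\le n$, $k\ge0$, form an orthonormal basis for the Hardy space $H^2(b\Omega)$. In other words, the map
$$Ug=\sum_{i=1}^nE_i\cdot(g_i\circ f)\tag{2.3}$$
is unitary from the vector valued Hardy space $H^2(\mathbb D,\mathbb C^n)$ onto $H^2(b\Omega)$. The vector $E=(E_1,\dots,E_n)$ has no zeroes in $\Omega$, because the constant function 1 belongs to $H^2(b\Omega)$.

The next lemma is a version of Jones's interpolation formula [11]. The points in it need not be distinct.

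**Lemma 2.1.** *Suppose $w_1,\dots,w_m\in\mathbb D$ satisfy $\sum_k(1-\rho(w_j,w_k)^2)\le B$ for each $j$. Then there are $h_j\in H^\infty(\mathbb D)$ with $h_j(w_j)=1$ and $\sum_j|h_j|\le2eB$ on $\mathbb D$.*

*Proof.* Order the points by increasing modulus, and set
$$\alpha_j(z)=\sum_{k\ge j}(1-|w_k|^2)\frac{1+\bar w_kz}{1-\bar w_kz},\qquad
h_j(z)=\left(\frac{1-|w_j|^2}{1-\bar w_jz}\right)^2\exp\frac{\alpha_j(w_j)-\alpha_j(z)}{2B}.$$
Since $1-|w_kw_j|^2\le2(1-|w_j|^2)$ for $k\ge j$, we have $\operatorname{Re}\alpha_j(w_j)\le2B$. Put $\beta_k=(1-|w_k|^2)^2/|1-\bar w_kz|^2$. Then $\operatorname{Re}\alpha_j(z)\ge\sum_{k\ge j}\beta_k$, and so
$$\sum_j|h_j(z)|\le e\sum_j\beta_j\exp\Bigl(-\frac1{2B}\sum_{k\ge j}\beta_k\Bigr)\le e\int_0^\infty e^{-x/2B}\,dx=2eB.\qquad\square$$

Finally, we shall use a device of Varopoulos (see [9, Chapter VII]). If $T=\{p_1,\dots,p_m\}$ and $M(T)\le M$, let $\omega=e^{2\pi i/m}$ and choose $G_j$ of norm at most $M$ with $G_j(p_k)=\omega^{jk}$. By Parseval's identity, the functions $B_k=(\frac1m\sum_{j=1}^m\omega^{-jk}G_j)^2$ satisfy
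$$B_k(p_k)=1\qquad\text{and}\qquad\sum_k|B_k|\le M^2.\tag{2.4}$$

## 3. Interpolation in an $n$-connected domain

Let $\Omega$, $f$, and $U$ be as in §2. Let $T\subset\Omega$ be finite, write $W=W(T)\ge1$, and for $p\in T$ choose $F_p$ of norm at most $W$ with $F_p(q)=\delta_{pq}$ on $T$. We shall prove that the points $w_p=f(p)$ satisfy
$$\sum_{p\in T}\bigl(1-\rho(w,w_p)^2\bigr)\le128\,n^2W^4\qquad\text{for all }w\in\mathbb D.\tag{3.1}$$
An estimate of this kind for vector valued reproducing kernels is due to Treil [14]. We give a short proof with an explicit constant.

Let $e_p=\overline{E(p)}/|E(p)|$, and define unit vectors in $H^2(\mathbb D,\mathbb C^n)$ by
$$x_p(\lambda)=\frac{\sqrt{1-|w_p|^2}}{1-\bar w_p\lambda}\,e_p .$$
Formula (2.3) shows that
$$\langle g,x_p\rangle=\sqrt{1-|w_p|^2}\,\langle g(w_p),e_p\rangle=\frac{\sqrt{1-|w_p|^2}}{|E(p)|}\,(Ug)(p).$$
Hence the vectors $y_p=U^{-1}(F_p\,Ux_p)$ satisfy
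$$\langle y_p,x_q\rangle=\delta_{pq},\qquad\|y_p\|\le W.\tag{3.2}$$
This is all that we shall use. If $\varphi$ is an automorphism of $\mathbb D$, the unitary map $g\mapsto(g\circ\varphi)\sqrt{\varphi'}$ sends $x_p$ to a unimodular multiple of the vector of the same form based at $\varphi^{-1}(w_p)$. We may therefore move any given point of $\mathbb D$ to the origin.

Set $\sigma=1/(2W)$. We first claim that, for any $w\in\mathbb D$, *at most $2n$ points $p$ satisfy $\rho(w,w_p)\le\sigma$*. We may assume that $w=0$. Suppose there are $m$ such points. For each of them, write $x_p=x_p(0)+x_p'$, where $\|x_p'\|=|w_p|\le\sigma$. By (3.2), the $m\times m$ identity matrix is the sum of $A=[\langle y_p,x_q(0)\rangle]$ and $R=[\langle y_p,x_q'\rangle]$. The rank of $A$ is at most $n$. The matrix $R$ is a product of two operators whose Hilbert–Schmidt norms are at most $\sqrt m\,W$ and $\sqrt m\,\sigma$, so its trace norm is at most $m/2$. If $\Pi$ is the orthogonal projection onto the kernel of $A$, then
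$$m-n\le\operatorname{tr}\Pi=\operatorname{tr}(R\,\Pi)\le m/2,$$
and the claim follows.

Next, consider the closed subspace $\mathcal M$ of all $g$ with $\langle g(w_p),e_p\rangle=0$ for every $p\in T$. It is invariant under multiplication by $\lambda$. By the Beurling–Lax theorem, $\mathcal M=\Theta H^2(\mathbb D,\mathbb C^l)$, where $l\le n$ and $\Theta$ is a bounded holomorphic $n\times l$ matrix whose boundary values are isometries. The columns of $\Theta$ belong to $\mathcal M$, so the range of $\Theta(w_p)$ is orthogonal to $e_p$.

Let $b_p(\lambda)=(\lambda-w_p)/(1-\bar w_p\lambda)$. By (3.2), $b_py_p\in\mathcal M$, and so $b_py_p=\Theta g$ with $\|g\|\le W$. We differentiate this identity at $w_p$ and take the inner product with $e_p$ to obtain
$$(1-|w_p|^2)^{-3/2}=|\langle\Theta'(w_p)g(w_p),e_p\rangle|\le\|\Theta'(w_p)\|\,W(1-|w_p|^2)^{-1/2},$$
where $\|\Theta'\|$ denotes the Hilbert–Schmidt norm. Thus $(1-|w_p|^2)\|\Theta'(w_p)\|\ge1/W$.

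Let $\Delta_p$ be the disc with center $w_p$ and radius $\sigma(1-|w_p|)$. For $\lambda\in\Delta_p$, we have $\rho(\lambda,w_p)\le\sigma$ and $1-|\lambda|^2\ge(1-|w_p|^2)/4$. Since $\|\Theta'\|^2$ is subharmonic,
$$\iint_{\Delta_p}\|\Theta'\|^2(1-|\lambda|^2)\,dA\ge\frac{\pi\sigma^2}{4W^2}\cdot\frac{1-|w_p|^2}{4}=\frac{\pi(1-|w_p|^2)}{64W^4}.$$
Our claim shows that no point lies in more than $2n$ of the discs $\Delta_p$. On the other hand, if $\Theta=\sum\Theta_k\lambda^k$, then
$$\iint_{\mathbb D}\|\Theta'\|^2(1-|\lambda|^2)\,dA=\pi\sum_k\frac k{k+1}\|\Theta_k\|^2\le\pi n.$$
Summing over $p$ gives (3.1) for $w=0$, and hence for every $w$.

Now let $h_p$ be the functions that Lemma 2.1 associates to the points $w_p$. Given data $|a_p|\le1$, the function $\sum_pa_pF_p\cdot(h_p\circ f)$ takes the value $a_p$ at $p$ and has norm at most $256e\,n^2W^5$. In view of (2.1), we have proved the following theorem.

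**Theorem 3.1.** *If $\Omega$ is a bounded $n$-connected plane domain with $C^\infty$ boundary, then*
$$M(S)\le700\,n^2\,W(S)^5$$
*for every countable set $S\subset\Omega$.*

## 4. From small values to zeroes

It is much easier to make a holomorphic function small on a set than to make it vanish there. In this section, we show that small values suffice for the construction of counterexamples.

Let $0<t\le1/16$. We shall say that a countable set $S\subset D$ is *$t$-peaked* if, for each $p\in S$, there is a function $\kappa_p\in H^\infty(D)$ with
$$\kappa_p(p)=1,\qquad\|\kappa_p\|_\infty\le1+t,\qquad|\kappa_p(q)|\le t\quad\text{for }q\in S-\{p\}.$$
Nothing is assumed about sums of the values $|\kappa_p(q)|$.

**Lemma 4.1.** *Let $0<\epsilon\le1/4$. If $S$ is $\epsilon^2$-peaked and is not interpolating, then $S$ has a finite subset $T$ with*
$$M(T)>1/\epsilon\qquad\text{and}\qquad W(T)\le1+3\epsilon.$$

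*Proof.* By (2.1), some finite subset $T$ has $M(T)>1/\epsilon$. Choose one with as few points as possible. If $p\in T$, then $M(T-\{p\})\le1/\epsilon$. Since $|\kappa_p|\le\epsilon^2$ on $T-\{p\}$, there is a function $G$ of norm at most $\epsilon$ that agrees with $\kappa_p$ on that set. The function $(\kappa_p-G)/(1-G(p))$ is one at $p$ and zero at the other points of $T$. Its norm is at most $(1+\epsilon^2+\epsilon)/(1-\epsilon)\le1+3\epsilon$. $\square$

We shall assemble finite sets like these into one sequence. To avoid repetition, let us call a sequence $\{p_j\}$ in $D$ *exceptional* if

1. there are $F_j\in H^\infty(D)$ with $F_j(p_k)=\delta_{jk}$ and $\|F_j\|_\infty\to1$, and
2. $\{p_j\}$ is not a finite union of interpolating sequences.

An exceptional sequence is, in particular, weakly interpolating and not interpolating. In the next lemma, $z^{(1)}$ denotes the first coordinate of the point $z$.

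**Lemma 4.2.** *Suppose that $D$ is a bounded domain on which $|z^{(1)}|<1$. Let $T_1,T_2,\dots$ be finite subsets of $D$ such that $M(T_k)\to\infty$, $W(T_k)\to1$, and*
$$\prod_{l<k}\ \prod_{p\in T_k}\ \prod_{q\in T_l}\rho(p^{(1)},q^{(1)})\ge1-2^{-k}\qquad\text{for each }k.\tag{4.1}$$
*Then the union $S$ of the $T_k$ is an exceptional sequence.*

*Proof.* Let $b_k$ be the Blaschke product in $z^{(1)}$ whose zeroes are the first coordinates of the points of $S-T_k$. By (4.1), this product converges, and
$$|b_k|\ge\gamma_k=\prod_{j\ge k}(1-2^{-j})\qquad\text{on }T_k.$$
For $p\in T_k$, take a function of norm at most $W(T_k)$ that is one at $p$ and zero on the rest of $T_k$, and multiply it by $b_k/b_k(p)$. We obtain a function $F_p$ that is one at $p$, vanishes on the rest of $S$, and has norm at most $W(T_k)/\gamma_k$. Since $\gamma_k\to1$, this proves (1).

Suppose that $S$ were the disjoint union of sets $S_1,\dots,S_m$ with $M(S_i)\le M<\infty$. Applying (2.4) to each $T_k\cap S_i$, we get functions $B_p$, $p\in T_k$, with $B_p(p)=1$ and $\sum|B_p|\le mM^2$. The sums $\sum a_pB_pF_p$ then show that $M(T_k)\le mM^2W(S)$ for all $k$, which is impossible. $\square$

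Note that, once $T_1,\dots,T_{k-1}$ and the number of points of $T_k$ have been fixed, condition (4.1) holds whenever the first coordinates of the points of $T_k$ are close enough to 1.

## 5. A domain with infinitely many holes

Fix $0<t\le1/16$ and let $\eta=t/8$. We shall construct a plane domain containing a $t$-peaked set that is not interpolating. The use of Cauchy integrals around widely separated holes goes back to Behrens [3].

We first define a family of closed discs, which we call *cells*. The only cell of generation 0 is $\{|z|\le1/2\}$. Suppose that $Q$ is a cell of generation $k$, and let $u$ be the affine coordinate that makes $Q$ the disc $\{|u|\le1\}$. Put $N=2^{k+4}$ and $u_j=\frac12e^{2\pi ij/N}$. We associate to $Q$

- the *hole* $\{|u|\le\eta\}$,
- the point $p_Q$ given by $u=(1+t)\eta$, and
- the $N$ *children* $Q_j=\{|u-u_j|\le N^{-3}\}$, which are cells of generation $k+1$.

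The centers $u_j$ are at least $2/N$ apart, so the children are disjoint.

Let $\Omega_{t,k}$ be what remains of $\mathbb D$ when the cells of generation $k$ and the holes of all earlier generations are removed. It is a disc minus finitely many disjoint closed discs. These domains increase with $k$, and we let $\Omega_t$ be their union. The set $\mathbb D-\Omega_t$ is a compact subset of $\{|z|\le1/2\}$. The boundary circle of every cell lies in $\Omega_t$, and so does the set $S$ of all the points $p_Q$.

The function $\eta/u$ is an Ahlfors map for the exterior of the hole of $Q$. Set $\kappa_Q=(1+t)\eta/u$. Every point of $S$ other than $p_Q$ lies in a child of $Q$ or outside $Q$, and so it satisfies $|u|\ge1/4$. Hence $|\kappa_Q|\le4(1+t)\eta\le t$ at those points, and $S$ is $t$-peaked.

Let $\mathbb E_k$ denote the average over the cells of generation $k$. The following lemma shows that no bounded holomorphic function takes the value $(-1)^k$ at the points of generation $k$ for every $k$. Thus $S$ is not interpolating.

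**Lemma 5.1.** *If $F\in H^\infty(\Omega_t)$, then $\mathbb E_kF(p_Q)$ converges as $k\to\infty$.*

*Proof.* We may assume that $|F|\le1$. Let $X_Q$ denote the mean value of $F$ on the boundary circle of $Q$. Fix a cell $Q$ of generation $k$, and use the coordinate $u$. At points of the annulus $\eta<|u|<1$ that lie outside the children, the Cauchy integral formula gives
$$F=h+\sum_{j=1}^Ng_j,\qquad g_j(u)=\frac1{2\pi i}\int_{bQ_j}\frac{F(v)}{u-v}\,dv,$$
where $h(u)=\sum_{m\in\mathbb Z}a_mu^m$ is holomorphic on the whole annulus. The coefficients with $m\ge0$ come from the circle $|u|=1$, and the others come from a circle just outside the hole. Hence
$$a_0=X_Q,\qquad|a_m|\le1,\qquad|a_{-m}|\le\eta^m\qquad(m\ge1).\tag{5.1}$$

We have $|g_j|\le N^{-2}$ at all points whose distance from $u_j$ is at least $2/N$. Furthermore, $g_j$ is holomorphic outside $Q_j$ and vanishes at infinity, so its mean on any larger concentric circle is zero. Averaging $F$ over a circle just outside $Q_j$, we find that $X_{Q_j}=h(u_j)+\sum_{l\ne j}g_l(u_j)$. Consequently,
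$$|X_{Q_j}-h(u_j)|\le1/N\qquad\text{and}\qquad|F(p_Q)-h(p_Q)|\le1/N.\tag{5.2}$$

By (5.1), $h$ and $h'$ are bounded by an absolute constant on the circle $|u|=1/2$. The averages of $h$ and $|h|^2$ over the points $u_j$ therefore differ from their means on this circle by $O(1/N)$. The Ahlfors map $\eta/u$ has constant modulus on the circle, and its powers are orthogonal there. If we put
$$\mathcal E_Q=\sum_{m\ne0}4^{-m}|a_m|^2,$$
we obtain from (5.2) that
$$\frac1N\sum_jX_{Q_j}=X_Q+O(2^{-k}),\qquad\frac1N\sum_j|X_{Q_j}|^2=|X_Q|^2+\mathcal E_Q+O(2^{-k}),$$
with absolute implied constants.

Now average over all cells of generation $k$. The first identity shows that $\mathbb E_kX_Q$ converges. Since $|X_Q|\le1$, the second shows that $\sum_k\mathbb E_k\mathcal E_Q<\infty$, and in particular that $\mathbb E_k\mathcal E_Q\to0$.

It remains to compare $F(p_Q)$ with $X_Q$. At $u=(1+t)\eta$, estimate (5.1) gives $|a_mu^m|\le(1+t)^{-|m|}$. Hence, for every positive integer $J$,
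$$|F(p_Q)-X_Q|\le\frac1N+C(J,t)\sqrt{\mathcal E_Q}+2\sum_{m>J}(1+t)^{-m}.$$
We apply $\mathbb E_k$, let $k\to\infty$, and then let $J\to\infty$ to see that $\mathbb E_k|F(p_Q)-X_Q|\to0$. This proves the lemma. $\square$

Lemma 4.1 now applies to $S\subset\Omega_t$ with $t=\epsilon^2$, and it produces a finite set $T$. By (2.2), we may replace $\Omega_t$ by $\Omega_{t,k}$ for a large $k$ without losing either estimate. This shows that the connectivity must appear in Theorem 3.1.

**Theorem 5.2.** *For each $\epsilon\in(0,1/4]$, there is a finitely connected domain bounded by circles that contains a finite set $T$ with $W(T)\le1+3\epsilon$ and $M(T)>1/\epsilon$.*

We can now answer Jones's question.

**Theorem 5.3.** *There is a bounded plane domain that contains an exceptional sequence. In particular, a weakly interpolating sequence in a plane domain need not be interpolating.*

*Proof.* Let $\epsilon_k=2^{-k-1}$. Let $D_k$ and $T_k^0\subset D_k$ be the domain and the set constructed for Theorem 5.2 with $\epsilon=\epsilon_k$. Thus $D_k$ is $\mathbb D$ minus finitely many disjoint closed discs, and these discs and $T_k^0$ all lie in $\{|z|\le1/2\}$. By (2.2), there is an $r_k\in(1/2,1)$ such that the domain $U_k=D_k\cap\{|z|<r_k\}$ satisfies $M_{U_k}(T_k^0)>1/\epsilon_k$.

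As $a\uparrow1$, the automorphisms $(z+a)/(1+az)$ of $\mathbb D$ tend to 1 uniformly on compact sets. We may therefore choose automorphisms $\varphi_k$ of this form, one after another, so that the discs $\varphi_k(\{|z|\le r_k\})$ are disjoint and tend to the point 1, and so that the sets $T_k=\varphi_k(T_k^0)$ satisfy (4.1). Let
$$\Omega=\bigcap_k\varphi_k(D_k).$$
This is $\mathbb D$ minus a family of disjoint closed discs that accumulate only at 1, and so it is a domain. Since $\varphi_k(U_k)\subset\Omega\subset\varphi_k(D_k)$, we have
$$M_\Omega(T_k)>1/\epsilon_k\qquad\text{and}\qquad W_\Omega(T_k)\le1+3\epsilon_k.$$
Lemma 4.2 completes the proof. $\square$

## 6. The ball and the bidisc

In two variables there is no need to make holes, because the circles on which we use orthogonality can be taken in the boundary of the domain.

Let $D$ be the bidisc or the unit ball in $\mathbb C^2$, and let $\|\cdot\|$ be the norm whose unit ball is $D$. Define
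$$\begin{aligned}
\alpha&=1,&\zeta(\theta)&=(e^{i\theta},e^{-i\theta})&&\text{for the bidisc,}\\
\alpha&=2,&\zeta(\theta)&=(e^{i\theta},e^{-i\theta})/\sqrt2&&\text{for the ball.}
\end{aligned}$$
Then $\|\zeta(\theta)\|=1$ for real $\theta$. For complex $\theta$ with imaginary part $y$, the norm is $e^{|y|}$ in the first case and $\sqrt{\cosh2y}$ in the second. In both cases,
$$\|\zeta(\theta)\|\le\exp(|y|^\alpha).\tag{6.1}$$

Let $\mathcal C\subset[0,1]$ be the middle thirds Cantor set, and fix $0<t\le1/16$. For each interval $I$ removed in the construction of $\mathcal C$, let $\theta_I$ be its midpoint and $|I|$ its length, and put
$$N_I=32\,|I|^{-\alpha},\qquad r_I=1-\frac{t^2}{3N_I}.$$
The number $N_I$ is an even integer. Let $S$ be the set of all points
$$p=r_I\,\lambda\,\zeta(\theta_I),\qquad\lambda^{N_I}=1.$$

We first check that $S$ is $t$-peaked. Fix $p$ as above, write $N=N_I$, and let
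$$\chi(\xi)=\frac{t/N}{t/N+1-\xi}.$$
On the closed unit disc, $|\chi|\le1$, and $|\chi(\xi)|\le t/2$ whenever $|1-\xi|\ge2/N$. Also, $\chi(r_I)=(1+t/3)^{-1}$. Define
$$\begin{aligned}
\kappa_p(z)&=(1+t/3)^2\,\chi(z^{(1)}\bar\lambda e^{-i\theta_I})\,\chi(z^{(2)}\bar\lambda e^{i\theta_I})&&\text{on the bidisc,}\\
\kappa_p(z)&=(1+t/3)\,\chi(\langle z,\lambda\zeta(\theta_I)\rangle)&&\text{on the ball.}
\end{aligned}$$
Then $\kappa_p(p)=1$ and $\|\kappa_p\|_\infty\le1+t$. It is enough to show that, at any other point $q=r'\lambda'\zeta(\theta')$ of $S$, one of the arguments of $\chi$ is at a distance of at least $2/N$ from 1.

Put $\mu=\lambda'\bar\lambda$ and $\delta=\theta'-\theta_I$. The arguments in question are $r'\mu e^{\pm i\delta}$ for the bidisc and $r'\mu\cos\delta$ for the ball. We shall use the inequality $|1-r\xi|\ge\frac12|1-\xi|$, which holds for $|\xi|=1$ and $0\le r\le1$.

If $q$ comes from the same interval $I$, then $\delta=0$ and $|1-\mu|\ge4/N$, and we are done. Otherwise, $|I|/2\le|\delta|\le1$. For the ball, we then have
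$$|1-r'\mu\cos\delta|\ge1-\cos\delta\ge\delta^2/4\ge|I|^2/16=2/N.$$
For the bidisc, the distance between the two numbers $\mu e^{\pm i\delta}$ is $2|\sin\delta|\ge|I|/2$. One of them is therefore at least $|I|/4$ from 1, and the corresponding argument is at least $|I|/8\ge2/N$ from 1. Thus $S$ is $t$-peaked.

We next show that $S$ is not interpolating. Suppose that $F$ is holomorphic on $D$, that $|F|\le M$, and that
$$F(r_I\lambda\zeta(\theta_I))=\lambda^{N_I/2}=\pm1$$
at every point of $S$. Expand $F=\sum_mP_m$ in homogeneous polynomials. The Cauchy estimates and the orthogonality of the powers $\lambda^m$ on the unit circle, applied to $\lambda\mapsto F(\lambda z)$, give
$$|P_m(z)|\le M\|z\|^m\quad(z\in\mathbb C^2),\qquad\sum_m|P_m(\zeta(\theta))|^2\le M^2\quad(\theta\in\mathbb R).\tag{6.2}$$

Multiply the interpolation conditions by $\lambda^{-N_I/2}$ and average over $\lambda$. The result is
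$$1=\sum_{j\ge0}r_I^{m_j}P_{m_j}(\zeta(\theta_I)),\qquad m_j=(j+\tfrac12)N_I.$$
The $j$-th term is at most $Me^{-jt^2/3}$ in modulus. Choose $J$, depending only on $M$ and $t$, so that the terms with $j\ge J$ contribute at most $1/2$. Then, for each $I$, there is a degree $m(I)$ with
$$N_I/2\le m(I)\le JN_I\qquad\text{and}\qquad|P_{m(I)}(\zeta(\theta_I))|\ge\frac1{2J}.$$

Consider the entire functions
$$g_I(s)=P_{m(I)}\bigl(\zeta(\theta_I+|I|s)\bigr).$$
By (6.1) and (6.2), $|g_I(s)|\le M\exp(32J|s|^\alpha)$, and so these functions form a normal family. No limit of them vanishes identically, because $|g_I(0)|\ge1/(2J)$. Hence no limit vanishes on all of the infinite compact set $\frac12+\mathcal C$. It follows that there is a $c>0$ such that $\max_{\frac12+\mathcal C}|g_I|>c$ for every $I$. Now $\theta_I+|I|(\frac12+\mathcal C)$ is the copy of $\mathcal C$ of length $|I|$ that lies immediately to the right of $I$. We have shown that
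$$\text{for every $I$, there is a $\theta\in\mathcal C$ within $|I|$ of $I$ with }\ |P_{m(I)}(\zeta(\theta))|>c.\tag{6.3}$$

On the other hand, by (6.2), the closed sets
$$A_k=\{\theta\in\mathcal C:\ |P_m(\zeta(\theta))|\le c\ \text{ for all }m\ge k\}$$
cover $\mathcal C$. By Baire's theorem, one of them contains a nonempty relatively open subset of $\mathcal C$. There are arbitrarily short intervals $I$ arbitrarily close to any point of this subset, and $m(I)\ge k$ when $I$ is short. This contradicts (6.3), and so $S$ is not interpolating.

**Theorem 6.1.** *The unit ball and the unit polydisc in $\mathbb C^d$, $d\ge2$, contain exceptional sequences. In particular, a weakly interpolating sequence in either domain need not be interpolating.*

*Proof.* The domain in $\mathbb C^d$ contains the corresponding domain in $\mathbb C^2$ as a slice, and it projects onto that slice. Subsets of the slice therefore have the same constants $M$ and $W$ in both domains, and we may assume that $d=2$.

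Let $\epsilon_k=2^{-k-1}$. The construction above with $t=\epsilon_k^2$, together with Lemma 4.1, gives finite sets $T_k^0$ with $M(T_k^0)>1/\epsilon_k$ and $W(T_k^0)\le1+3\epsilon_k$. For $0<a<1$, both domains have an automorphism whose first coordinate is $(z^{(1)}+a)/(1+az^{(1)})$. Automorphisms preserve $M$ and $W$. Choosing $a$ close enough to 1 at each step, we move the sets $T_k^0$ to sets $T_k$ that satisfy (4.1). The theorem now follows from Lemma 4.2. $\square$

Thus Amar's theorem [2] does not extend to $p=\infty$.

## 7. Other domains

The examples for the ball are made of finite sets, and so they can be moved to any domain that is close to the ball near one boundary point. We finish by carrying this out.

Let $\mathbb B$ be the unit ball in $\mathbb C^d$. We shall use a theorem of Deng, Guan, and Zhang [8] and of Kim and Zhang [12]. Suppose that $D\subset\mathbb B$ is a domain, that $q\in bD\cap b\mathbb B$, and that $bD$ is $C^2$ smooth near $q$. The theorem states that, for each $r<1$ and all $z\in D$ close enough to $q$, there is a one-to-one holomorphic map $\psi_z:D\to\mathbb B$ with $\psi_z(z)=0$ and $\psi_z(D)\supset r\mathbb B$.

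**Theorem 7.1.** *Every bounded domain with $C^2$ boundary in $\mathbb C^d$, $d\ge2$, contains an exceptional sequence.*

*Proof.* After a dilation and a unitary change of coordinates, we may assume that $D\subset\mathbb B$ and that $q=(1,0,\dots,0)$ is a boundary point of $D$. Let $T_k^0\subset\mathbb B$ be the finite sets from the proof of Theorem 6.1. By (2.2), there is an $r_k<1$ with $T_k^0\subset r_k\mathbb B$ and $M_{r_k\mathbb B}(T_k^0)>1/\epsilon_k$.

For $z$ near $q$, choose $\psi_z$ with $r=r_k$, and set $T_k=\psi_z^{-1}(T_k^0)$. Since $r_k\mathbb B\subset\psi_z(D)\subset\mathbb B$, we have
$$M_D(T_k)>1/\epsilon_k\qquad\text{and}\qquad W_D(T_k)\le1+3\epsilon_k.$$
The first coordinate of $\psi_z^{-1}$ maps $r_k\mathbb B$ into $\mathbb D$, and its value at the origin tends to 1 as $z\to q$. By Montel's theorem and the maximum principle, it tends to 1 on $T_k^0$. We may therefore choose $z$ at each step so that (4.1) holds, and Lemma 4.2 applies. $\square$

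## References

1. J. Agler and J. E. McCarthy, *Interpolating sequences on the bidisk*, Internat. J. Math. **12** (2001), 1103–1114.
2. E. Amar, *On linear extension for interpolating sequences*, Studia Math. **186** (2008), 251–265.
3. M. Behrens, *The maximal ideal space of algebras of bounded analytic functions on infinitely connected domains*, Trans. Amer. Math. Soc. **161** (1971), 359–379.
4. S. R. Bell, *Complexity of the classical kernel functions of potential theory*, Indiana Univ. Math. J. **44** (1995), 1337–1369. (We refer to the 1993 arXiv version.)
5. B. Berndtsson, *Interpolating sequences for $H^\infty$ in the ball*, Indag. Math. **47** (1985), 1–10.
6. B. Berndtsson, S.-Y. A. Chang, and K.-C. Lin, *Interpolating sequences in the polydisc*, Trans. Amer. Math. Soc. **302** (1987), 161–169.
7. L. Carleson, *An interpolation problem for bounded analytic functions*, Amer. J. Math. **80** (1958), 921–930.
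8. F. Deng, Q. Guan, and L. Zhang, *Properties of squeezing functions and global transformations of bounded domains*, Trans. Amer. Math. Soc. **368** (2016), 2679–2696.
9. J. B. Garnett, *Bounded analytic functions*, Academic Press, New York, 1981.
10. W. K. Hayman and E. F. Lingham, *Research problems in function theory (new edition)*, arXiv:1809.07200.
11. P. W. Jones, *$L^\infty$ estimates for the $\bar\partial$ problem in a half-plane*, Acta Math. **150** (1983), 137–152.
12. K.-T. Kim and L. Zhang, *On the uniform squeezing property of bounded convex domains in $\mathbb C^n$*, Pacific J. Math. **282** (2016), 341–358.
13. E. L. Stout, *Bounded holomorphic functions on finite Riemann surfaces*, Trans. Amer. Math. Soc. **120** (1965), 255–285.
14. S. R. Treil, *Geometric methods in spectral theory of vector-valued functions: some recent results*, Oper. Theory Adv. Appl. **42** (1989), 209–280.
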